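\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Ass}[Thm]{Assumption}
\renewcommand{\qedsymbol}{\textbf{q.e.d.}}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\At}{\widetilde A}\newcommand{\CT}{\mathcal T}
\newcommand{\CTb}{\overline{\mathcal T}}\newcommand{\CD}{\mathcal D}
\newcommand{\CB}{\mathcal B}\newcommand{\CP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}\newcommand{\fj}{\mathfrak j}
\newcommand{\bM}{\mathbf M}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\tr}{tr}
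\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Extensions of motives associated to the cusps of unitary Shimura varieties, and non-critical values of Asai $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $\tau$ be a conjugate self-dual cuspidal representation of $\GL_r$ over a CM field, whose archimedean exponents are integers at least $2n$ apart, for some $n\ge2$. The cusps of a Shimura variety for $U(rn,rn)$ are resolved by configurations of toric varieties. From these we construct classes in $K_{2n-1}$, which define extensions of Tate motives by the Asai motive of $\tau$. We prove that their regulators span a $\Qb$-structure of Deligne cohomology. Up to an algebraic factor, its determinant is the one predicted by the conjectures of Beilinson and Deligne for the quotient of the Asai $L$-value at $n$ by an adjacent critical value. The case $r=1$ corresponds to Borel's theorem on zeta values.

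\medskip\noindent Keywords: intersection cohomology, extensions of motives, Beilinson's conjecture, Asai $L$-functions, residual representations.
\end{abstract}

\noindent{\footnotesize Math.\ Subj.\ Class.\ (2020) numbers: 19F27 (11F67, 11F75, 14F42, 14F43, 14G35).}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

The purpose of this article is to prove an analogue, for motives of arbitrary rank, of Borel's theorem \cite{Bo2} relating $K_{2n-1}$ of a number field to the value at $n$ of its zeta function.

Such an analogue is predicted by Beilinson \cite{Be}, and the first difficulty is to find extensions of motives at all. Wildeshaus \cite{W}, after Harder \cite{Ha} and Caspar \cite{Cs}, looks for them in singular varieties. The exceptional fibre of a resolution maps to the intersection motive. When that fibre is built from rational varieties, one obtains an extension of a Tate motive by a pure motive. For the cusp of a Hilbert modular surface, it detects the fundamental unit. We apply the same principle to the zero-dimensional cusps of unitary Shimura varieties.

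Let $E$ be a CM field, $F$ its maximal real subfield, and $d=[F:\Q]$. Fix integers $n\ge2$ and $r\ge1$ with $e:=rd\ge2$. Put $\varepsilon=(-1)^{n-1}$.

\begin{Ass}\label{ass}
The representation $\tau$ of $\GL_r(\A_E)$ is cuspidal and conjugate self-dual, and its partial Asai $L$-function $L^+(s)$ has a pole at $s=1$. At each archimedean place $v$, it is induced from characters $(z/\bar z)^{a_{v,i}}$, $1\le i\le r$, where
\[
a_{v,i}\in\mathbb Z\;,\qquad a_{v,i}-a_{v,i+1}\ge2n\;.
\]
\end{Ass}

Write $L^-(s)$ for the twist of $L^+(s)$ by the quadratic character $\eta$ of $E/F$. The \emph{Asai motive} $\bM$ of $\tau$ is a Hecke multiplicity space in the intersection cohomology of a Shimura variety for $U(rn,rn)$ (Definition~\ref{mot}). It has weight zero and rank $dr^2$. The complexified Deligne cohomology of $\bM^\vee(n)$ is the dual of $\bM^{0,0}$. Its dimension is $e$, which is the order of vanishing at $1-n$ of the Asai $L$-function of sign $\varepsilon$.

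\begin{Thm}\label{main}
There are a smooth projective variety $\At$ over $\Q$ and a sub-space $\Xi\subset CH_m(\At,2n-1)$, supported on a union of toric varieties, with the following properties.

\noindent (i) The $\Qb$-span of the regulators of the elements of $\Xi$ is a $\Qb$-structure of $(\bM^{0,0})^\vee$. In particular, the regulator has the full rank $e$.

\noindent (ii) The determinant of this $\Qb$-structure, with respect to a basis of $\bM^{0,0}$ whose Gram matrix for the polarization is algebraic, belongs to
\[
\Qb^{\,*}\cdot\pi^{\,en+\varepsilon\,dr(r+1)/2}\cdot\frac{L^\varepsilon(n)}{L^\varepsilon(n+\varepsilon)}\;.
\]
\end{Thm}

The point $n+\varepsilon$ is critical. Formula~(ii), including the power of $\pi$, is the quotient of Beilinson's conjecture at $n$ by Deligne's conjecture at $n+\varepsilon$ (Remark~\ref{beil}). The theorem applies to all symmetric powers of a newform of weight at least $2n+1$ with trivial character and without complex multiplication (Example~\ref{sym}).

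Let us say what is not proved. We do not show that the regulator is injective, or that our classes extend to integral models. We do not determine the algebraic factor. The elements of $\Xi$ are genuine higher Chow cycles, but $\bM$ is cut out in realizations, by Hecke operators, Chern classes and the adjoint of a Lefschetz operator. The $L$-functions are the automorphic ones. Their equality with those of $\bM$ is an instance of Kottwitz's conjecture \cite[\S10]{Ko}, which we do not use.

The earlier cases of Beilinson's formula for cuspidal representations that are known to us concern groups of small rank, and rest on units or Eisenstein symbols; see for example \cite{Be,Ki}, and \cite{ABH} for recent work on a regulator of rank two. Caspar's extension was generalized to Hilbert modular varieties in \cite{DS,Si}. The closest precedent for our method is due to Looijenga \cite{Lo2}, who found Borel's regulator in the behaviour of Chern classes at the boundary of Siegel modular varieties. We replace Chern classes by residues of Eisenstein series. For the twist $n=1$, which we do not consider, a relation between adjoint motives and the cohomology of arithmetic groups was conjectured by Prasanna and Venkatesh \cite{PV}. Their point of view suggested the shape of Theorem~\ref{formula}.

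Section~\ref{1} constructs the cycles. Section~\ref{2} expresses their regulators as secondary periods near the cusps. Sections~\ref{3} and~\ref{4} treat the residual representations of linear and unitary groups attached to $\tau$, and the differential forms they define. Petersson norms are computed in Section~\ref{5}. In Section~\ref{6}, we show that the periods on the linear groups respect an exterior algebra structure, and evaluate their determinant. These results are combined in Section~\ref{7}, and Section~\ref{8} gives two examples.

\medskip
\textbf{Notations and conventions}: Higher Chow groups have rational coefficients and are indexed by dimension. We regard $\Qb$ as a sub-field of $\C$, and write $x\sim y$ if $x/y\in\Qb^{\,*}$. A CM type of $E$ is fixed, and $J$ denotes the set of the $e$ pairs $\iota=(v,i)$. We put $L(s)=L^+(s)L^-(s)$, the partial $L$-function of $\tau\times\tau^\vee$, and write $L^*(1)$ for its residue. The pole of $L^+$ is simple, and $L^-(1)\ne0,\infty$ \cite{Sh}. The representation $\tau$ is everywhere tempered \cite{Ca}. Its Satake parameters are algebraic, so the choice of the omitted Euler factors does not affect our formulae.

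\section{The motive of the exceptional fibre}\label{1}

For $k\ge1$, let $U_k$ be the restriction to $\Q$ of the unitary group of the skew-Hermitian form $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on $E^{rk}\oplus E^{rk}$, and let $G_k=\Res_{E/\Q}\GL_{rk}$. In this section, $k=n$, and we write $W=W_1\oplus W_2$ for the underlying space. The stabilizer of $W_1$ is the Siegel parabolic $P=G_nN$, where $a\in G_n$ acts as $\mathrm{diag}(a,a^{*-1})$. The symmetric space $\CD$ is the product of $d$ copies of the space of complex matrices $Z$ of size $rn$ such that $Y=(Z-Z^*)/2i$ is positive definite.

Let $K_f$ be a neat principal congruence sub-group for the lattice $\mathcal O_E^{2rn}$. Then
\[
X(\C)=U_n(\Q)\backslash\bigl(\CD\times U_n(\A_f)/K_f\bigr)
\]
for a Shimura variety $X$ over $\Q$ attached to the group of rational similitudes. Its level is generated by the principal congruence sub-group and the elements $\mathrm{diag}(u,1)$, $u\in\widehat{\mathbb Z}^*$. The finite group defined by these elements permutes the components at principal level freely, so the constructions below can be made at principal level and then descended.

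Let $X^*$ be the Baily--Borel compactification. Fix $t\ge0$. Let $A\to X$ be the $2t$-th fibre power of the universal Abelian scheme, and $\At$ a smooth projective toroidal compactification of $A$ over $\Q$. We recall its structure over the cusps represented by elements of $G_n(\A_f)$ \cite[Chaps.~6, 7, 9 and Thm.~12.4]{P}.

The component of $A(\C)$ containing such a cusp is the quotient of $\CD\times W_\R^{2t}$ by the semi-direct product of an arithmetic group $\Gamma$ and a lattice. Replacing $\Gamma$ by $\Gamma\cap P(\Q)$ gives a covering. Let $\CT$ be the disjoint union of these coverings, one for each of our cusps. The coordinates $(Z,w_1-Zw_2)$ identify $\CD\times W_\R^{2t}$ with a tube domain over the cone
\[
C\subset N(\R)\oplus W_{1,\R}^{2t}
\]
of vectors with positive definite first component. Hence each component of $\CT$ has the form $\Gamma'\backslash T^+$. Here $T^+$ is an open subset of a torus $T$, stable under the compact torus $T_c$, and $\Gamma'$ acts by group automorphisms of $T$.

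The compactification is defined by a smooth $\Gamma'$-invariant fan. Take the interior of the closure of $T^+$ in the torus embedding, and divide by $\Gamma'$. We obtain a manifold $\CTb\supset\CT$ and a holomorphic map $\CTb\to\At(\C)$. The group $\Gamma'$ permutes freely the torus orbits whose cones meet $C$, with finitely many classes. The quotient of their union is identified with a closed sub-variety
\[
D\subset\At\;,
\]
the fibre over our cusps. By the choice of the level, its strata are split tori over $\Q$.

Squaring on $T$ defines an endomorphism $[2]$ of $\CT$, $\CTb$ and $D$. As in \cite{LR}, we use it to separate weights. Fix $m\ge0$. Choose a polynomial over $\Q$ that is congruent to $1$ modulo a high power of $x-2^m$, and to $0$ modulo a high power of $x-2^a$ for all other $a$ between $0$ and $\dim A$. Denote by $\varpi$ its value at $[2]_*$, and by $\varpi^*$ its value at $[2]^*$.

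\begin{Prop}\label{lift}
For all $i$, the operator $\varpi$ is idempotent on $CH_m(D,i)$ and on the homology of $D(\C)$ and $\CT$. The cycle class is an isomorphism
\[
\varpi\,CH_m(D,i)\xrightarrow{\ \sim\ }\varpi\,H_{2m+i}(D(\C),\Q)\;.
\]
\end{Prop}

\begin{proof}
Let $O$ be a split torus of dimension $a$, with character group $X^*(O)$. Then
\[
CH_m(O,\bullet)=\bigoplus_c{\textstyle\bigwedge}^cX^*(O)\otimes H^\bullet_{\mathcal M}\bigl(\Q,\Q(a-m-c)\bigr)\;,
\]
and $[2]_*$ acts by $2^{a-c}$ on the $c$-th summand. The eigenvalue $2^m$ thus belongs to the twist zero, where motivic cohomology is $\Q$. Borel--Moore homology of $O(\C)$ is $\bigoplus_c\bigwedge^cX^*(O)\otimes\Q$, with the same eigenvalues. This proves the analogous claim for $O$. The claim for $D$ follows by localization and the Five Lemma. For $\CT$, use the Leray spectral sequence of the fibration with fibre $T_c$.
\end{proof}

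Multiply the imaginary parts in the tube domain by a large real number. This pushes any compact subset of $\CT$ into any given neighbourhood of $D(\C)$, and such neighbourhoods can be chosen to retract onto $D(\C)$. We get a map
\[
sp:H_\bullet(\CT,\Q)\longrightarrow H_\bullet(D(\C),\Q)\;.
\]
It commutes with $[2]_*$, and $b$ and $sp(b)$ have the same image in $H_\bullet(\CTb,\Q)$.

\begin{Def}
Put $w=m+n$. For $b\in H_{2w-1}(\CT,\Q)$, let $\xi_b\in CH_m(\At,2n-1)$ be the direct image of the class corresponding to $\varpi\,sp(b)$ under Proposition~\ref{lift}. Denote by $\Xi$ the space of all $\xi_b$.
\end{Def}

Thus $\xi_b$ is a morphism $\Q(m)[2w-1]\to M(D)\to M(\At)$ in Voevodsky's category. It plays the role of the morphism defined by a polygon of rational curves in \cite{W}.

\section{Computation of the regulator}\label{2}

Real Deligne--Beilinson cohomology is represented by a ring object in the category of motives \cite{HS}. For any proper variety $S$, there is therefore a pairing
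\[
H^{2w}_{\mathcal D}(S_\C,\R(w))\times CH_m(S,2n-1)\longrightarrow\C/\R(n)=\R(n-1)\;,
\]
compatible with morphisms. On the image of $H^{2w-1}(S(\C),\C)$, it is $(2\pi i)^{-m}$ times evaluation on the cycle class. For $S=\At$, the first group is $(2\pi i)^w$ times the space of real classes $\alpha$ of type $(w,w)$. Write $\reg(\xi)(\alpha)$ for the pairing, extended $\C$-linearly in $\alpha$. It is the component of Beilinson's regulator dual to $H^{w,w}(\At)$.

Averaging over $T_c$ is well-defined on $\CT$ and $\CTb$. We denote it by $\psi\mapsto\psi^\natural$, and call its fixed points \emph{invariant} forms. As usual, $F^w$ consists of the forms of holomorphic degree at least $w$.

\begin{Lem}\label{prim}
Let $\psi\in F^w$ be a closed invariant form on $\CT$ or on $\CTb$. Then $\varpi^*\psi$ is the differential of an invariant form in $F^w$.
\end{Lem}

\begin{proof}
Orbits of $T_c$ have bases of invariant Stein neighbourhoods. By the Dolbeault lemma and averaging, the invariant forms of type $(a,\bullet)$ give a fine resolution of the sheaf $\mathcal F^a$ of invariant holomorphic $a$-forms, on the quotient by $T_c$. Sections of $\mathcal F^a$ are locally constant combinations of $a$-fold products of logarithmic differentials of characters. On the quotient, $[2]$ is a scaling, isotopic to the identity through scalings that preserve $\mathcal F^a$. Hence $[2]^*$ acts by $2^a$ on the cohomology of $\mathcal F^a$. The cohomology of the complex of invariant forms in $F^w$ is thus annihilated by $\prod_{a\ge w}([2]^*-2^a)$. Since $w>m$, it is annihilated by $\varpi^*$.
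\end{proof}

A form on $A(\C)$ has \emph{logarithmic growth} if its coefficients in logarithmic frames, and their derivatives along logarithmic vector fields, are bounded by powers of logarithms of the boundary coordinates. The complex of such forms, filtered by $F$, computes the cohomology of $A(\C)$ with its Hodge filtration, and its differential is strict \cite[\S2]{BKK}. Forms defined by automorphic forms have logarithmic growth, since automorphic forms are of uniform moderate growth (see \cite[\S2]{Hr}).

\begin{Prop}\label{regul}
Let $\omega$ be a closed form of type $(w,w)$ on $A(\C)$, of logarithmic growth. Let $\alpha\in H^{w,w}(\At)$ restrict to the class of $\omega$. Suppose that on $\CT$,
\[
\omega^\natural=d\eta'=d\eta''
\]
for invariant forms $\eta'\in F^w$ and $\eta''\in\overline F{}^w$. Then, with a universal sign,
\[
\reg(\xi_b)(\alpha)=\pm\tfrac12(2\pi i)^n\int_{\varpi b}(\eta'-\eta'')\;.
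\]
\end{Prop}

\begin{proof}
Averaging does not change cohomology classes on $\CT$. Lemma~\ref{prim} and its conjugate therefore show:
\begin{equation}\tag{$*$}
\text{closed forms in $F^w$ or $\overline F{}^w$ have integral zero over $\varpi b$.}
\end{equation}
For a closed form $\psi$ of type $(w,w)$ on $\CT$, write $\varpi^*\psi^\natural=d\zeta'=d\zeta''$, with $\zeta'\in F^w$ and $\zeta''\in\overline F{}^w$. Put $I(\psi)=\int_{\varpi b}(\zeta'-\zeta'')$. By $(*)$, this is independent of the choices. In particular, $I(\omega)$ is the integral in the statement.

Represent $\alpha$ by a smooth closed form of type $(w,w)$. By strictness, $\alpha-\omega=d\theta'=d\theta''$ on $A(\C)$, with $\theta'\in F^w$ and $\theta''\in\overline F{}^w$. The weights of $H^{2w-1}(A(\C),\C)$ are at least $2w-1$, so this space equals $F^w+\overline F{}^w$. By $(*)$, the closed form $\theta'-\theta''$ has integral zero over $\varpi b$. Hence $I(\omega)=I(\alpha)$.

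It remains to compare $I(\alpha)$ with the regulator. We may assume that $\alpha$ is real. Resolve $D$ by the semi-simplicial variety whose components are indexed by chains of cones meeting $C$, modulo $\Gamma'$, the component of a chain being the closure of its smallest orbit. These are smooth proper toric varieties. Averaging is compatible with the face maps, and is the identity on the Dolbeault cohomology of each component. So $\alpha$ and $\alpha^\natural$ define the same class in the Deligne cohomology of $D$.

The class on $D$ defining $\xi_b$ is fixed by $\varpi$, so we may pair it with $\varpi^*\alpha^\natural$ instead of $\alpha$. By Lemma~\ref{prim} for $\CTb$, the latter form equals $d\zeta$, with $\zeta\in F^w$. Its Deligne class is then the image of $\pm\frac12(2\pi i)^w[\zeta-\bar\zeta]$. Finally, $\varpi\,sp(b)$ and $\varpi b$ are homologous in $\CTb$.
\end{proof}

Taking $\omega=0$, we see that $\reg(\xi_b)(\alpha)$ depends only on the restriction of $\alpha$ to $A$.

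\section{Residual representations}\label{3}

From now on, $G$ denotes either $G_k$ with $1\le k\le2n$, or $U_k$ with $1\le k\le n$. Let $P_0$ be the standard parabolic with Levi factor $G_1^k$. Let $I(s)$ be the representation obtained by normalized induction from $\tau|\det|^{s_1}\boxtimes\dots\boxtimes\tau|\det|^{s_k}$. Put
\[
s_0=\bigl(\tfrac{k-1}2,\tfrac{k-3}2,\dots,\tfrac{1-k}2\bigr)\ \text{ for }G_k\;,\qquad s_0=\bigl(k-\tfrac12,\dots,\tfrac32,\tfrac12\bigr)\ \text{ for }U_k\;,
\]
\[
\mathcal L(G_k)=\prod_{b=2}^k\frac{L^*(1)}{L(b)}\;,\qquad\mathcal L(U_k)=\prod_{b=1}^k\frac{L^*(1)}{L^-(2b-1)\,L^+(2b)}\;.
\]
We divide by the connected split centre $A_G$. We normalize measures so that maximal compact sub-groups have rational volume, and the volume forms of the symmetric spaces are algebraic at the base point.

The following is known \cite{J,MW1,JLZ}. We recall the argument since we need the constants.

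\begin{Prop}\label{res}
The multiple residue $\Res$ of the Eisenstein series at $s_0$ maps $I(s_0)$ onto an irreducible representation $\Pi=\Pi(G)$ in the discrete spectrum, which is the Langlands quotient at every place.

\noindent (i) The constant term of $\Res f$ along $P_0$ lies in $I(-s_0)$. Up to an algebraic factor, it is obtained from $f$ by applying the long intertwining operators at the places omitted from the $L$-functions, and multiplying by $\mathcal L(G)$. Here $f$ is spherical at all other places.

\noindent (ii) Let $Q$ be a standard parabolic. If $Q\not\supset P_0$, then the constant terms of $\Pi$ along $Q$ vanish. If $Q$ has Levi factor $\prod_aG_{k_a}$, then they lie in the representation induced from a twist of $\boxtimes_a\Pi(G_{k_a})$.

\noindent (iii) There is $\gamma\in\Qb^{\,*}$ such that $\langle\Res f,\phi\rangle=\gamma\,\langle f,\phi_{P_0}\rangle$ for all $f\in I(s_0)$ and $\phi\in\Pi$.
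\end{Prop}

\begin{proof}
The constant term of the Eisenstein series along $P_0$ is a sum of intertwining operators. The local operators are holomorphic at $s_0$, because $\tau$ is tempered and $s_0$ is dominant and regular. Each inverted root contributes a factor $L(z)/L(z+1)$ with $z=s_a\pm s_b$, or $L^+(z)/L^+(z+1)$ with $z=2s_a$. At $s_0$, we have $z=1$ for the simple roots, and $z\ge2$ for the others. Only the longest Weyl element inverts all simple roots. It alone contributes to the multiple residue, and its factors telescope to $\mathcal L(G)$. This proves (i).

The only cuspidal exponent is $-s_0$. By Langlands' criterion \cite[I.4.11]{MW2}, the residue is square integrable, and so are its constant terms on Levi sub-groups, modulo the centre. A unitary quotient of a standard module is its Langlands quotient. Claim (ii) follows from this, from the cuspidal support, and from the description of the discrete spectrum of linear groups \cite{MW1}.

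For (iii), choose a pseudo-Eisenstein series whose Mellin transform takes the value $f$ at $s_0$. By unfolding, its scalar product with $\phi$ is $\langle f,\phi_{P_0}\rangle$, up to the normalization of measures. Its projection to $\Pi$ is $\Res f$, by Langlands' argument \cite{La}. Indeed, move the contour in the scalar product formula across $s_0$. All terms other than the multiple residue are integrals over contours where $\|\mathrm{Re}\,s\|<\|s_0\|$. They do not contribute to the eigenspace of the Casimir operator containing $\Pi$.
\end{proof}

\section{Residual differential forms}\label{4}

Let $K\subset G(\R)$ be the standard maximal compact sub-group, $\CD=G(\R)/K$, and $\fp$ the complexified tangent space at the base point. Let $B\subset P_0(\R)$ be the standard Borel sub-group. Index the basis of $E^{rk}$ lexicographically by pairs $(a,i)$, where $a\le k$ and $i\le r$. Let $\mathbb S=U(1)^J$ act on the vector $(a,i)$ at the place $v$ through the coordinate $(v,i)$. This embeds $\mathbb S$ into $B\cap K$. Its centralizer is
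\[
G'=\GL_k(\C)^J\quad\text{resp.}\quad G'=U(k,k)^J\;.
\]
A prime will denote intersection with $G'$, and $\CD'\subset\CD$ is the symmetric space of $G'$.

Let $V$ be the irreducible representation whose dual has the infinitesimal character of $\Pi_\infty$. For $U_k$, the highest weight of $V^\vee$ at $v$ has the entries $a_{v,i}-k(r+1-2i)$, each repeated $2k$ times. For $G_k$, we have $V^\vee=V_1\otimes\overline V{}_1^\vee$, where $V_1$ has the entries $a_{v,i}-k(r+1-2i)/2$, each repeated $k$ times. These weights are dominant by Assumption~\ref{ass}. In the second case, $V$ is algebraic up to a half-integral power of $|\det|$. In both cases, it defines a Hecke equivariant local system over $\Qb$ on the locally symmetric spaces $S(G)$ with symmetric space $\CD/A_G$.

Fix real numbers $h_{v,1}>\dots>h_{v,r}$. Call the value on them of a weight of $\mathbb S$ its \emph{height}. The part of maximal height of $\bigwedge\fp\otimes V^\vee$ is $\ell\otimes\bigwedge\fp'$. Here the line $\ell$ is the product of the highest line of $V^\vee$ and of the determinant of the part of $\fp$ of positive height. Its degree is
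\[
q_k:=dk^2r(r-1)/2
\]
for $G_k$, and its bidegree is $(q_k,q_k)$ for $U_k$. Adding up weights, we find that $K'$ acts on $\ell$ by
\[
\mu=\prod_\iota{\det}^{2a_\iota}\quad\text{resp.}\quad\mu=\prod_\iota({\det}\boxtimes{\det})^{a_\iota}\;.
\]
We also write $\mu$ for the $K$-type with this extreme weight.

The representation $I_\infty:=I(-s_0)_\infty$ is induced from a character of $B$, which agrees with $\mu$ on $B\cap K$. By Frobenius reciprocity, the complex $C^\bullet(\fg,K;I_\infty\otimes V)$ consists of the $V$-valued forms on $\CD$ that transform under $B$ by this character. Such a form is the same as a $(B\cap K)$-equivariant linear form on $\bigwedge\fp\otimes V^\vee$. Let $\omega_0$ be the one dual to an algebraic generator of $\ell$.

A $B'$-invariant form $\nu$ on $\CD'$ is given by a $(B\cap K)$-invariant element of $\bigwedge\fp'^*\subset\bigwedge\fp^*$. It thus extends to a $B$-invariant form $\tilde\nu$ on $\CD$.

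\begin{Lem}\label{model}
(i) The map $\nu\mapsto\tilde\nu\wedge\omega_0$ is an isomorphism from the complex of $B'$-invariant forms on $\CD'$ onto $C^\bullet(\fg,K;I_\infty\otimes V)$.

\noindent (ii) If $\nu$ is $G'$-invariant, then $\tilde\nu\wedge\omega_0$ takes its values in the $K$-type $\mu$ of $\Pi_\infty\subset I_\infty$. For $G=G_k$, all cochains of $\Pi_\infty$ are of this form.

\noindent (iii) If $Q$ has Levi factor $\prod_aG_{k_a}$ and $\nu$ is $Q'$-invariant, then $\tilde\nu\wedge\omega_0$ takes its values in the induced representation of Proposition~\ref{res}~(ii).
\end{Lem}

\begin{proof}
An equivariant linear form is supported on the part of maximal height. This shows that the map in (i) is bijective.

The $K$-type $\mu$ occurs once in $I_\infty$, and it is the lowest one. For $G_k$, this is standard. For $U_k$, work at one place. Write $\mu=(a;a)$, and let $\rho$ be the half sum of the positive roots of $U(rk)$. If $(\mu_1;\mu_2)$ occurs, then $2a$ is a weight of $\mu_1\otimes\mu_2$. Hence
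\[
|\mu_1+2\rho|^2+|\mu_2+2\rho|^2\ge\tfrac12|\mu_1+\mu_2+4\rho|^2\ge2|a+2\rho|^2\;,
\]
with equality only if $\mu_1=\mu_2=a$. Lowest $K$-types belong to the Langlands quotient \cite[Thm.~6.6.15]{V}, so $\mu$ lies in $\Pi_\infty$.

If $\nu$ is $G'$-invariant, then the linear form $\nu\wedge\omega_0$ is an eigenvector for $K'$ of extreme height. It is therefore an extreme weight vector for $K$, and generates the dual of $\mu$. This proves the first part of (ii). The same argument for the maximal compact sub-group of the Levi factor of $Q$ proves (iii). For $G_k$, the representation $\Pi_\infty$ is unitarily induced from the character $\prod_\iota(\det/\overline{\det})^{a_\iota}$ of $G'$. Frobenius reciprocity then gives the second part of (ii).

Since $\Pi_\infty$ is unitary, its cochains are closed \cite[II.3.1]{BW}. So $d\omega_0=0$. The form $d\tilde\nu-\widetilde{d\nu}$ is $\mathbb S$-invariant and vanishes on $\CD'$. Each of its monomials thus has factors of both positive and negative height, and is killed by $\omega_0$. This completes the proof of (i).
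\end{proof}

For $\phi\in\Pi_f$ and $G'$-invariant $\nu$, we obtain a closed $V$-valued automorphic differential form $\omega(\nu,\phi)$. For $Q'$-invariant $\nu$, we obtain a form $\omega_Q(\nu,\phi)$ on the covering defined by $Q(\Q)$. When both exist, the second is the constant term of the first. We write $\phi_Q\in\boxtimes_a\Pi(G_{k_a})_f$ for the value at $1$ of the constant term of $\phi$.

\begin{Lem}\label{face}
Let $Q=M_QN_Q$ with $M_Q=\prod_aG_{k_a}$, and let $\nu$ be closed and $Q'$-invariant. Denote by $\nu_Q$ its restriction to the symmetric space of $M_Q'$.

\noindent (i) Under the geodesic action of the split centre $A_Q$ of $M_Q$, the form $\omega_Q(\nu,\phi)$ is a finite sum of homogeneous forms. Their weights are those that occur in $\nu$, and are negatives of sums of roots of $\fn_Q'$. The part of weight zero corresponds to $\nu_Q$.

\noindent (ii) On the components represented by $M_Q(\A_f)$, the class of $\omega_Q(\nu,\phi)$ is the image of the class of $\omega(\nu_Q,\phi_Q)$ under an injection defined over $\Qb$ and independent of $\nu$ and $\phi$.
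\end{Lem}

\begin{proof}
The geodesic action preserves the complex of Lemma~\ref{model}~(i), and is trivial on its cohomology. The cocycle $\omega_0$ spans the term of lowest degree, so it is fixed. This gives (i). By Cartan's formula, the parts of non-zero weight are exact.

Identify $\fp$ with the sum of $\fn_{Q,\C}$ and the tangent space for $M_Q$. Then $\omega_0$ is the product of a vector $\kappa\in\bigwedge\fn_Q^*\otimes V$ and of the top form on the part of positive height of the second summand. The vector $\kappa$ has extreme height and is an eigenvector for $M_Q'$. It thus generates an irreducible $M_Q$-module $V_Q$. The part of $\bigwedge\fn_Q^*\otimes V$ of the same height is $\kappa\wedge\bigwedge\fn_Q'^*$. Hence $\kappa$ is not a coboundary for Lie algebra cohomology. It is a cocycle, since $A_Q$ has no invariants in $\fn_Q$.

So $V_Q$ is a Kostant constituent of $H^\bullet(\fn_Q,V)$. By its extreme weight, it is the coefficient module of $\boxtimes_a\Pi(G_{k_a})$, up to twist. The part of weight zero of our form is $\omega(\nu_Q,\phi_Q)$, with values in $V_Q$. Finally, the decomposition of the cohomology of the covering into the groups $H^\bullet(S(M_Q),H^\bullet(\fn_Q,V))$ is defined over $\Qb$ (see \cite{GHM}).
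\end{proof}

Let us name the $G'$-invariant forms. For $G_k$, the space $\CD'$ is a product of cones of positive Hermitian matrices $Y_\iota$. The invariant forms are the exterior algebra on
\[
x_{\iota,h}=\tr\,(Y_\iota^{-1}dY_\iota)^{2h-1}\;,\qquad\iota\in J\;,\ 1\le h\le k\;.
\]
The same expression vanishes for $h>k$. For $U_k$, put $\theta_\iota=Y_\iota^{-1}\partial Y_\iota$. The invariant forms are the cohomology of a product of Grassmannians. They are generated by the real Chern forms
\[
c_{\iota,h}=(2\pi i)^{-h}\tr\,(d\theta_\iota+\theta_\iota^2)^h\;,\qquad1\le h\le k\;.
\]

\begin{Lem}\label{cs}
There is a $P'$-invariant form $\eta_{\iota,h}\in F^h$ with $d\eta_{\iota,h}=c_{\iota,h}$. On the product of the cones $\{Z_\iota=iY_\iota\}$, we have
\[
c_{\iota,h}=0\;,\qquad\eta_{\iota,h}-\bar\eta_{\iota,h}=2\gamma_h\,(2\pi i)^{-h}x_{\iota,h}\;,\qquad\gamma_h\in\Q^*\;.
\]
\end{Lem}

\begin{proof}
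Take the Chern--Simons form
\[
\eta_{\iota,h}=(2\pi i)^{-h}\,h\int_0^1\tr\bigl(\theta_\iota\,(u\,d\theta_\iota+u^2\theta_\iota^2)^{h-1}\bigr)\,du\;.
\]
It lies in $F^h$ because $\theta_\iota$ is of type $(1,0)$. It is invariant because $P'$ conjugates $\theta_\iota$ by constant matrices. On the cones, $\theta_\iota=\frac12Y_\iota^{-1}dY_\iota$. There $\eta_{\iota,h}$ equals the closed form $\gamma_h(2\pi i)^{-h}x_{\iota,h}$, with
\[
\gamma_h=\frac h2\int_0^1\Bigl(\frac{u^2}4-\frac u2\Bigr)^{h-1}du\ne0\;.
\]
Now use $\bar x_{\iota,h}=(-1)^{h-1}x_{\iota,h}$.
\end{proof}

\section{Rational structures and Petersson norms}\label{5}

Let $\Omega_k$ be the algebra of $G'$-invariant forms for $G_k$ that descend modulo $A_G$. It is the exterior algebra on the spaces $\mathfrak x_h$, $1\le h\le k$. Here $\mathfrak x_h$ is spanned by the $x_{\iota,h}$ if $h\ge2$, and by the differences $x_{\iota,1}-x_{\iota',1}$ if $h=1$.

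\begin{Prop}\label{ratl}
The classes of the $\omega(\nu,\phi)$, for $\nu\in\Omega_k$ and $\phi\in\Pi_f$, span a sub-space of $H^\bullet(S(G_k),V)$ that is defined over $\Qb$.
\end{Prop}

\begin{proof}
Weighted cohomology and its map to ordinary cohomology are defined over $\Qb$ \cite{GHM}. By \cite[Thm.~A]{N}, one of the two middle weighted cohomologies is computed by the functions that, with all their derivatives, stay square integrable after multiplication by any power of the logarithm of the height. These include the square integrable automorphic forms.

Conversely, a closed square integrable form is cohomologous to a harmonic one, and the latter comes from the discrete spectrum \cite{BG}. So the image of the discrete spectrum in cohomology is defined over $\Qb$. By \cite{MW1}, strong multiplicity one and Lemma~\ref{model}~(ii), our sub-space is its $\Pi_f$-isotypic part.
\end{proof}

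For $U_k$, write $IH^\bullet$ for the intersection cohomology of the Baily--Borel compactification with coefficients in $V$, where $V$ is given weight zero. It equals $L^2$-cohomology \cite{Lo1,SS}. This identification respects Hodge structures, by a recent theorem of Looijenga (see \cite[\S1]{CHZ}).

The next statement is our only use of the endoscopic classification. For the weighted fundamental lemma on which that classification rests, see \cite{HD}.

\begin{Prop}\label{ih}
Let $G=U_k$. The $\Pi_f$-isotypic part of $IH^{2q_k}$ consists of the $\omega(1,\phi)$. The multiplicity space of $\Pi_f$ in $IH^{2q_k+2}(q_k+1)$ has dimension $dr^2$ and Hodge types
\[
(a_{v,i}-a_{v,j},\,a_{v,j}-a_{v,i})\;,\qquad1\le i,j\le r\;.
\]
The maps $\phi\mapsto\omega(c_{\iota,1},\phi)$ are a basis of its part of type $(0,0)$.
\end{Prop}

\begin{proof}
The Arthur parameter of $\Pi$ is the simple parameter $\tau\boxtimes[2k]$. Its component group is trivial, and $\Pi_f$ belongs to the associated $L$-packets. By \cite[Thm.~2.5.2, Prop.~8.4.1]{M} and \cite{AMR}, the discrete representations with finite part $\Pi_f$ are therefore the products of $\Pi_f$ with the members of an Adams--Johnson packet, each occurring once.

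These members are the modules $A_{\mathfrak q}(\lambda)$ with Levi factors
\[
\prod_\iota U(k+u_\iota,k-u_\iota)\;,\qquad\sum_iu_{v,i}=0\ \text{ for all }v\;.
\]
By \cite[Thm.~5.5, Prop.~6.19]{VZ}, the cohomology of such a module is that of the compact dual of its Levi factor, shifted by $2q_k+\sum u_\iota^2$. The difference of its two Hodge indices is $\pm2\sum u_\iota a_\iota$. In degrees up to $2q_k+2$, either $u=0$, which gives $\Pi_\infty$, or $u$ has exactly two non-zero entries, equal to $1$ and $-1$.
\end{proof}

The class of $\omega(1,\phi)$ is non-zero for $\phi\ne0$. This follows from Lemma~\ref{face} for $P_0$, the irreducibility of $\Pi_f$, and the injectivity of cuspidal cohomology \cite{Bo1}.

\begin{Def}
Call $\phi\in\Pi_f$ \emph{arithmetic} if the class of $\omega(1,\phi)$ is defined over $\Qb$, in $H^\bullet(S(G_k),V)$ resp.\ in $IH^\bullet$. Call an automorphic form \emph{arithmetic} if it is a sum of coefficients of such forms $\omega(1,\phi)$ with respect to algebraic vectors of $\bigwedge\fp\otimes V^\vee$.
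\end{Def}

By Propositions~\ref{ratl} and~\ref{ih}, this defines $\Qb$-structures on $\Pi_f$ and on $\mu\otimes\Pi_f$. These representations are irreducible. Hence all scalar products of arithmetic forms are algebraic multiples of one non-zero number $\CP(G)$. Put $\CP=\CP(G_1)$.

\begin{Prop}\label{norm}
(i) We have $\CP(G)\sim\CP^k/\bigl(\pi^{N(G)}\mathcal L(G)\bigr)$, where
\[
N(G_k)=dr^2k(k-1)/2\;,\qquad N(U_k)=dr^2k(k-1)+dkr(r+1)/2\;.
\]
(ii) We have $\CP(U_k)\sim\pi^{ek^2}$.
\end{Prop}

\begin{proof}
(i) Products of arithmetic forms on $G_1$ induce $\Qb$-structures on the $\mu$-isotypic parts of $I(s_0)$ and $I(-s_0)$. The pairing between them has values in $\CP^k\,\Qb$. By Lemma~\ref{face} for $P_0$, a form in $\mu\otimes\Pi_f$ is arithmetic if and only if its constant term is.

At the finite places, the intertwining operators at $s_0$ are defined over $\Qb$. Indeed, they are rational functions of the parameter, defined over any field of definition of the inducing representation (see \cite[IV.1]{Wa}).

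At infinity, factor the operator into operators of rank one. There is one for each restricted root in the unipotent radical of $P_0(\R)$, hence $N(G)$ in total. The numbers $a_\iota$ and $s_a\pm s_b$ occurring here are integers, and so are the $s_a+\frac12$ for $U_k$. So on algebraic $K$-finite vectors, each of these operators is given by convergent integrals of one of the forms
\[
\int_\C\frac{p(z,\bar z)}{(1+z\bar z)^c}\,dz\,d\bar z\;,\qquad\int_\R\frac{p(x)}{(1+x^2)^c}\,dx\;,
\]
with $c\in\mathbb Z$ and $p$ a polynomial over $\Qb$. These integrals lie in $\pi\Qb$. The composite is non-zero on $\mu$, since $\mu$ lies in the Langlands quotient.

By Proposition~\ref{res}~(i), the form $\Res f/(\pi^{N(G)}\mathcal L(G))$ is thus arithmetic whenever $f$ is. Now apply Proposition~\ref{res}~(iii).

(ii) The Shimura variety has dimension $2q_k+ek^2$. For arithmetic $\phi\neq0$, consider the intersection number of $\omega(1,\phi)$, its conjugate, and the $ek^2$-th power of the ample class. It is algebraic. It is non-zero, since the class of $\omega(1,\phi)$ is primitive. The ample class is represented by $\pi^{-1}$ times an invariant form that is algebraic at the base point. So this number is $\sim\pi^{-ek^2}\CP(U_k)$.
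\end{proof}

\begin{Cor}\label{ratio}
We have
\[
\frac{\CP(G_n)}{\CP(G_{n-1})}\sim\pi^{\,en+\varepsilon\,dr(r+1)/2}\,\frac{L^\varepsilon(n)}{L^\varepsilon(n+\varepsilon)}\;.
\]
\end{Cor}

\begin{proof}
By Proposition~\ref{norm}~(i), the left side is $\sim\pi^{-dr^2(n-1)}L(n)\,\CP/L^*(1)$. Comparing (i) and (ii) for $U_k$ and $U_{k-1}$, or for $U_1$ alone if $k=1$, gives
\[
\frac{\CP}{L^*(1)}\sim\frac{\pi^{\,e(2k-1)+2dr^2(k-1)+dr(r+1)/2}}{L^-(2k-1)\,L^+(2k)}\;.
\]
Take $k$ such that $n=2k-1$ or $n=2k$.
\end{proof}

\section{The determinant of the periods}\label{6}

In this section, $G=G_k$. We follow the plan of \cite{Bo2}: identify the periods with a rational structure on an exterior algebra, then compute its top degree. The multiplication comes from the boundary of the locally symmetric space.

Let $\Lambda_k$ be the graded dual of $\Omega_k$. Restriction to block diagonal matrices maps $x_{\iota,h}$ to $x_{\iota,h}\otimes1+1\otimes x_{\iota,h}$. Dually, it makes $\Lambda_1\subset\Lambda_2\subset\cdots$ a chain of exterior algebras, and the elements of $\mathfrak x_h$ vanish on decomposable elements. Let $y_k\in\Lambda_k$ be dual to the product of all elements of the standard bases of $\mathfrak x_1,\dots,\mathfrak x_k$.

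For arithmetic $\phi\ne0$, put
\[
\CB_k=\Bigl\{\,\nu\mapsto\int_b\omega(\nu,\phi)\ \Big|\ b\in H_\bullet\bigl(S(G_k),V^\vee(\Qb)\bigr)\Bigr\}\subset\Lambda_k\;.
\]
By Proposition~\ref{ratl}, the image of $\Omega_k$ in $\Hom_{G(\A_f)}(\Pi_f,H^\bullet(S(G_k),V))$ is defined over $\Qb$. Evaluation at $\phi$ is injective on it, and $\CB_k$ is the dual $\Qb$-structure. So $\CB_k$ is independent of $\phi$ and of the level, and $\CB_k\otimes_{\Qb}\C\to\Lambda_k$ is injective.

\begin{Lem}\label{mult}
We have $1\in\CB_k$, and $\CB_k\cdot\CB_{k'}\subset\CB_{k+k'}$ if $k+k'\le2n$. Consequently, if $k\le n$, $u,u'\in\CB_k$ and $uu'\in\C\CB_k$, then $uu'\in\CB_k$.
\end{Lem}

\begin{proof}
The first claim is the definition of arithmetic vectors. For the second, apply Lemma~\ref{face} to the parabolic $Q$ with Levi factor $G_k\times G_{k'}$. Choose an arithmetic $\phi$ with $\phi_Q\ne0$. The case $\nu=1$ shows that $\phi_Q$ is arithmetic. Every element of $\CB_k\otimes\CB_{k'}$ is thus given by a cycle over $\Qb$ on the covering defined by $Q$, and we push this cycle forward to $S(G_{k+k'})$.

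For the last claim, we now know that $\CB_k\subset\CB_{2n}$ and $uu'\in\CB_{2n}$. Since $\CB_{2n}\otimes\C$ injects into $\Lambda_{2n}$, we have $\CB_{2n}\cap\C\CB_k=\CB_k$.
\end{proof}

Let $\fj_k\subset\Omega_k$ be the ideal generated by $\mathfrak x_k$ if $k\ge2$, and put $\fj_1=\Omega_1$. Let $\vartheta$ be the automorphism $g\mapsto{}^tg^{-1}$ of $G_k$. It transforms $\Pi$ and $V$ into their duals, inverts $\mathbb S$, and acts on each $\mathfrak x_h$ by a sign. For the trivial representation, results like the next one are due to Franke \cite{F}.

\begin{Lem}\label{decay}
Let $\nu\in\fj_k$. Then $\omega(\nu,\phi')$ defines a cohomology class with compact support. Given an arithmetic $\phi\ne0$, one can choose an arithmetic $\phi'$ such that for all $\nu\in\fj_k$ and $\nu'\in\Omega_k$, the Poincar\'e pairing of $\vartheta^*\omega(\nu,\phi')$ with $\omega(\nu',\phi)$ equals
\[
\pm\gamma\,\CP(G_k)\,y_k(\vartheta^*\nu\wedge\nu')\;.
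\]
Here $\gamma\in\Qb^{\,*}$, and the sign depends only on the degrees.
\end{Lem}

\begin{proof}
On a Siegel set, use the coordinates $t_\alpha=a^{-\alpha}$, for the simple roots $\alpha$, and coordinates on the compact factor. Express forms in terms of the $d\log t_\alpha$, the differentials of the other coordinates, and a flat basis of $V$. For $\omega=\omega(\nu,\phi')$ with any $\nu\in\Omega_k$, write
\[
\omega=\sum_Q\omega^Q\;,\qquad\omega^Q=\sum_{Q_1\subset Q}(-1)^{\dim A_{Q_1}/A_Q}\,\omega_{Q_1}\;,
\]
the sums being over standard parabolics. The form $\omega^Q$ decreases rapidly in the simple roots of $M_Q$ \cite[I.2.12]{MW2}. Its weights under $A_Q$ are among those of $\omega_Q$. By Proposition~\ref{res}~(ii) and Lemma~\ref{face}~(i), the coefficients of $\omega$ are therefore bounded.

If $\nu\in\fj_k$, then $\nu_Q=0$ for every maximal parabolic $Q\supset P_0$. So every weight of every $\omega_Q$ involves all the simple roots outside $M_Q$. The coefficients of $\omega$ are then $O(\prod_\alpha t_\alpha)$. The same estimates hold after applying the $t_\alpha\partial/\partial t_\alpha$ and derivatives on the compact factor.

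On the Borel--Serre compactification, the forms satisfying the second estimate are a fine resolution of the extension of $V$ by zero. Indeed, near the boundary, integration along one $t_\alpha$, starting from $0$, is a contracting homotopy. This gives the class with compact support. By Stokes' theorem, its pairing with the class of a closed form with bounded coefficients is the integral of their product.

Let us evaluate this integral. Both cochains take their values in a single $K$-type. By Schur orthogonality, the integral is a fixed multiple of the product of the extreme weight vectors $\vartheta^*(\nu\wedge\omega_0)$ and $\nu'\wedge\omega_0$. This product is proportional to $y_k(\vartheta^*\nu\wedge\nu')$. Both $\vartheta^*$ and complex conjugation respect the $\Qb$-structures on cohomology. So the multiple is an algebraic number times the scalar product of two arithmetic forms, and it is non-zero for a suitable $\phi'$.
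\end{proof}

\begin{Thm}\label{det}
Let $h\le n$. The restrictions to $\mathfrak x_h$ of the elements of $\CB_h$ form a $\Qb$-structure of $\mathfrak x_h^\vee$. Denote by $R_h$ its determinant on the standard basis. Then
\[
R_1R_2\cdots R_k\sim\CP(G_k)\qquad\text{for all }k\le n\;.
\]
\end{Thm}

\begin{proof}
For $k\ge2$, let $\Lambda_k^<\subset\Lambda_k$ be spanned by the monomials containing fewer than $e$ generators of degree $2k-1$. Put $\Lambda_1^<=\Lambda_1$. By Lemma~\ref{decay} and Poincar\'e duality,
\[
\Lambda_k^<\subset\C\CB_k\;.
\]
Since $e\ge2$, the space $\Lambda_h^<$ contains the whole of degree $2h-1$ of $\Lambda_h$. So we can choose elements $u_{h,1},u_{h,2},\ldots\in\CB_h$ of this degree whose restrictions form a basis of $\mathfrak x_h^\vee$.

The $u_{h,a}$ with $h\le k$ generate $\Lambda_k$ freely. The monomials in them that omit at least one $u_{k,a}$ form a basis of $\Lambda_k^<$; for $k=1$, take all monomials. By Lemma~\ref{mult} and induction on the length, these monomials belong to $\CB_k$. In degree $2k-1$, they are thus a $\Qb$-basis of $\CB_k$. As $\mathfrak x_k$ kills products, the first claim follows. The product of all $u_{h,a}$ with $h\le k$ is
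\[
u=\pm R_1\cdots R_k\cdot y_k\;.
\]

Let $k\ge2$. Choose $x\ne0$ in $\mathfrak x_k$ with all $u_{k,a}(x)$ algebraic. Let $\partial$ be the transpose of multiplication by $x$. It is a derivation of $\Lambda_k$. It kills $\Lambda_{k-1}$ and maps the $u_{k,a}$ to algebraic numbers. Hence $\partial u\in\CB_k$.

On the other hand, $x$ takes algebraic values on $\CB_k$. So the class of $\omega(x,\phi')$ is defined over $\Qb$. It lifts to cohomology with compact support, and therefore has a lift defined over $\Qb$. Two lifts have the same pairing with any class that itself has a lift. By Lemma~\ref{decay}, this applies to the classes defined by $\fj_k$. The same lemma now shows that some element of $\CB_k$ agrees with $\CP(G_k)\,\partial y_k$ on $\fj_k$.

The annihilator of $\fj_k$ is $\Lambda_{k-1}$, which is spanned by elements of $\CB_k$. So the image of $\CB_k$ in $\Lambda_k/\Lambda_{k-1}$ is a $\Qb$-structure of its complex span. It contains both $R_1\cdots R_k\,\partial y_k$ and $\CP(G_k)\,\partial y_k$. Since $e\ge2$, the element $\partial y_k$ is non-zero in this quotient. This proves the formula for $k\ge2$.

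For $k=1$, we have $u\in\CB_1$ and $\fj_1=\Omega_1$. The same argument applies with $x=1$.
\end{proof}

\section{An extension of motives}\label{7}

Let $G=U_n$ and $q=q_n$. Choose an arithmetic $\phi\in\Pi_f$ with $\phi_P\ne0$. By Lemma~\ref{face}, the vector $\phi_P$ is arithmetic for $G_n$. In Section~\ref{1}, choose $K_f$ fixing $\phi$.

Since $-1$ acts trivially on $V$, there are an integer $t$ and an embedding over $\Qb$
\[
V\hookrightarrow(W^*)^{\otimes2t}\otimes\C\subset{\textstyle\bigwedge}^{2t}(W^{2t})^*\otimes\C\;.
\]
This fixes $A$ and $\At$. Forms on $X$ with values in $V$ become forms on $A$, invariant along the fibres, and $H^\bullet(X(\C),V)$ becomes a direct summand of $H^{\bullet+2t}(A(\C),\C)$. Put $m=q+t$ and $w=m+n$.

The Hodge circle acts trivially on the highest line of $V^\vee$. So $\omega_0$ has type $(m,m)$ on $A$. If $\nu$ is $G'$-invariant of type $(n,n)$, then $\omega(\nu,\phi)$ has type $(w,w)$ and logarithmic growth. Its class comes from intersection cohomology, hence has weight $2w$. It therefore lifts to a class $\alpha(\nu)\in H^{w,w}(\At)$.

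\begin{Thm}\label{formula}
There is a surjective linear map
\[
H_{2w-1}(\CT,\Qb)\longrightarrow H_{q+2n-1}\bigl(S(G_n),V^\vee(\Qb)\bigr)\;,\qquad b\longmapsto\bar b\;,
\]
with the coefficient module of $G_n$ on the right, such that
\[
\reg(\xi_b)\bigl(\alpha(c_{\iota,n})\bigr)=\pm\gamma_n\int_{\bar b}\omega(x_{\iota,n},\phi_P)\qquad\text{for all }\iota\in J\;.
\]
If $\nu$ is a product of two invariant forms of positive degree, then $\reg(\xi_b)(\alpha(\nu))=0$.
\end{Thm}

\begin{proof}
The map is the transpose of the injection of Lemma~\ref{face}~(ii), followed by the inclusion into the cohomology of $\CT$.

By linearity, it suffices to treat $\nu=c_{\iota,h}\wedge\nu_1$, with $\nu_1$ invariant of type $(n-h,n-h)$. The average of $\omega(\nu,\phi)$ on $\CT$ is its constant term $\omega_P(\nu,\phi)$. By Lemmas~\ref{model} and~\ref{cs}, it has the two primitives
\[
\eta'=\omega_P(\eta_{\iota,h}\wedge\nu_1,\phi)\in F^w\;,\qquad\eta''=\omega_P(\bar\eta_{\iota,h}\wedge\nu_1,\phi)\in\overline F{}^w\;.
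\]

The map $[2]$ is induced by the scalar matrix $a=\sqrt2\in G_n(\R)$, followed by multiplication by $\sqrt2$ on $W_\R$. On the constant terms along $P$, the element $a$ acts by $|\det a|_E^{(r-1)n/2}=2^q$. The second map contributes $2^t$. Hence $[2]^*(\eta'-\eta'')=2^m(\eta'-\eta'')$, and Proposition~\ref{regul} gives
\[
\reg(\xi_b)(\alpha(\nu))=\pm\tfrac12(2\pi i)^n\int_b(\eta'-\eta'')\;.
\]
By Lemma~\ref{face}, the class of $\eta'-\eta''$ is determined by the restriction of $(\eta_{\iota,h}-\bar\eta_{\iota,h})\wedge\nu_1$ to the cones. By Lemma~\ref{cs}, this restriction is zero if $h<n$. For $h=n$ and $\nu_1=1$, it is $2\gamma_n(2\pi i)^{-n}x_{\iota,n}$.
\end{proof}

The classes $\omega(c_{\iota,n},\phi)$ have degree $2q+2n$, where the multiplicity space of $\Pi_f$ is large. It remains to locate the Asai motive in that space.

\begin{Def}\label{mot}
The \emph{Asai motive} of $\tau$ is the space of Hecke equivariant maps
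\[
\bM=\Hom\bigl(\Pi_f^{K_f},IH^{2q+2}(X^*,V)\bigr)(q+1)\;.
\]
\end{Def}

We embed it into intersection cohomology by evaluation at $\phi$. By Proposition~\ref{ih}, the classes $v_\iota=\omega(c_{\iota,1},\phi)$ are a basis of $\bM^{0,0}$. All other Hodge types $(c,-c)$ have $|c|\ge2n$. Hence
\[
H^1_{\mathcal D}\bigl(\C,\bM^\vee(n)\bigr)\otimes\C=(\bM^{0,0})^\vee\;.
\]

The Chern classes of automorphic vector bundles have lifts to $H^\bullet(X^*(\C),\C)$ that become rational on a toroidal compactification \cite{GP}. Intersection cohomology is pure, so it is annihilated by the kernel of the pull-back. The lifts therefore act on it by morphisms of rational Hodge structures. On $L^2$-cohomology, they act through the invariant Chern forms \cite{Z}.

Apply this to the Hodge bundle given by the CM type. We get operators $\lambda$ and $\chi$, of degrees $2$ and $2n$, which act on the forms $\omega(\nu,\phi)$ by multiplying $\nu$ with $\sum_\iota c_{\iota,1}$ and $\sum_\iota c_{\iota,n}$, respectively. The first is a Lefschetz operator, up to a rational factor. Let $\lambda^\vee$ be the lowering operator of its $\mathfrak{sl}_2$-triple, and put
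\[
\Theta=[\lambda^\vee,\chi]:\bM\longrightarrow IH^{2q+2n}(X^*,V)(q+n)\;.
\]
Restrict to $A$, and lift to a morphism of Hodge structures $\bM\to H^{2w}(\At)(w)$. Its transpose maps the regulator of $\xi_b$ to $(\bM^{0,0})^\vee$. By Proposition~\ref{regul}, the result does not depend on the lift. This is the regulator of Theorem~\ref{main}.

\begin{Lem}\label{theta}
We have $\Theta v_\iota=\omega(-2n\,c_{\iota,n}+\nu,\phi)$, where $\nu$ is a sum of products of two invariant forms of positive degree.
\end{Lem}

\begin{proof}
The algebra of $G'$-invariant forms is the tensor product of $e$ copies of the cohomology of a Grassmannian of dimension $n^2$. By uniqueness of $\mathfrak{sl}_2$-triples, $\lambda^\vee$ acts on it as the sum of the lowering operators $\lambda_\iota^\vee$ of the factors. An index $\iota'\ne\iota$ contributes $(\lambda_{\iota'}^\vee c_{\iota',n})\,c_{\iota,1}$. The index $\iota$ contributes
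\[
\lambda_\iota^\vee(c_{\iota,1}c_{\iota,n})-c_{\iota,n}\,\lambda_\iota^\vee c_{\iota,1}
=c_{\iota,1}\,\lambda_\iota^\vee c_{\iota,n}+(n^2-2n)\,c_{\iota,n}-n^2c_{\iota,n}\;.
\]
Since $n\ge2$, the forms $\lambda_{\iota'}^\vee c_{\iota',n}$ have positive degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{formula} and Lemma~\ref{theta}, the regulator of $\xi_b$ takes the value
\[
\mp2n\gamma_n\int_{\bar b}\omega(x_{\iota,n},\phi_P)
\]
on $v_\iota$. Under $v_\iota\mapsto x_{\iota,n}$, the $\Qb$-span of the regulators is thus the restriction of $\CB_n$ to $\mathfrak x_n$. By Theorem~\ref{det}, it is a $\Qb$-structure, whose determinant on the $v_\iota$ is
\[
R_n\sim\CP(G_n)/\CP(G_{n-1})\;.
\]
Corollary~\ref{ratio} evaluates this quotient. Finally, the Gram matrix of the $v_\iota$ is a rational matrix, computed on the product of Grassmannians, times the algebraic intersection number used in the proof of Proposition~\ref{norm}~(ii). Any other basis with algebraic Gram matrix differs from this one by a matrix whose determinant has algebraic absolute value; for real bases, the determinant itself is algebraic.
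\end{proof}

\begin{Rem}\label{beil}
Let us compare with the conjectures. Let $M$ be a polarized motive over $\Q$ with the Hodge numbers of $\bM$, such that complex conjugation acts on $M^{0,0}$ by $\varepsilon$. Put $s=dr(r-1)/2$. Let $c$ and $c'$ be the determinants of the period maps
\[
M_B^{-\varepsilon}\longrightarrow M_{dR}/F^0\;,\qquad M_B^{\varepsilon}\longrightarrow M_{dR}/F^1\;.
\]
The polarization gives $c\sim c'$. Let $R$ be the determinant of the regulator on an orthonormal real basis of $M^{0,0}$. The conjectures of Beilinson and Deligne read
\[
L(M,n)\sim R\,\pi^{ns}c\;,\qquad L(M,n+\varepsilon)\sim\pi^{(n+\varepsilon)(s+e)}c'\;.
\]
Since $s+e=dr(r+1)/2$, their quotient is the formula of Theorem~\ref{main}~(ii).
\end{Rem}

\section{Two examples}\label{8}

\begin{Ex}
Let $r=1$, $d\ge2$ and $\tau=1$. Then $\Pi$ is trivial, and the $\alpha(c_{\iota,n})$ are multiples of the Chern characters of the $d$ Hodge bundles. The extensions $\xi_b$ are the analogues, for $K_{2n-1}$, of the Kummer--Chern--Eisenstein extensions of \cite{Cs,W}. We have $L^+=\zeta_F$ and $L^-=L(\,\cdot\,,\eta)$. By the theorem of Siegel and Klingen, $L^\varepsilon(n+\varepsilon)\sim\pi^{d(n+\varepsilon)}$. So the determinant is $\sim\zeta_F(n)$ for odd $n$, and $\sim L(n,\eta)$ for even $n$, in agreement with \cite{Bo2}.
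\end{Ex}

\begin{Ex}\label{sym}
Let $E$ be imaginary quadratic. Let $f$ be a newform of weight $\kappa\ge2n+1$, with trivial character and without complex multiplication. For $r\ge2$, the base change of $\Sym^{r-1}f$ to $E$ is cuspidal \cite{NT}, and its consecutive exponents differ by $\kappa-1$. If $r$ is even, twist it by a unitary Hecke character extending $\eta$. The resulting $\tau$ satisfies Assumption~\ref{ass}. In the unitary normalization,
\[
L^\varepsilon(s)=\prod_{i=0}^{r-1}L\bigl(s,\Sym^{2i}f\otimes\eta^{\,i+n-1}\bigr)\;.
\]
Theorem~\ref{main} provides $r$ classes in $K_{2n-1}$ of a smooth projective variety over $\Q$ whose regulator determinant is
\[
\sim\ \pi^{\,rn+\varepsilon\,r(r+1)/2}\prod_{i=0}^{r-1}\frac{L\bigl(n,\Sym^{2i}f\otimes\eta^{\,i+n-1}\bigr)}{L\bigl(n+\varepsilon,\Sym^{2i}f\otimes\eta^{\,i+n-1}\bigr)}\;.
\]
For Ramanujan's $\Delta$, this applies to $n=2,3,4,5$ and every $r\ge2$.
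\end{Ex}

\end{document}
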